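\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}

\title[Potential estimates and the Wiener criterion]{Two-sided potential estimates and the Wiener criterion for a nonlocal $p$-parabolic equation}
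\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the parabolic fractional $p$-Laplace equation with $0<s<1$, $p>2$, a measurable kernel, and an arbitrary finite nonnegative measure in space-time as right hand side. We show that the solution is comparable, from above and from below, to an explicit nonlinear potential of the measure. From this we derive a necessary and sufficient Wiener criterion for the regularity of a boundary point of an arbitrary bounded open subset of $\R^{n+1}$.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines, up to multiplicative constants, the solutions of
\begin{equation}\label{eq:main}
u_t+\Lc u=\mu\qquad\text{in }\R^n\times\R,
\end{equation}
where $\mu\ge0$ is a measure and
\[
\Lc u(x,t)=2\,\mathrm{P.V.}\int_{\R^n}|u(x,t)-u(y,t)|^{p-2}\bigl(u(x,t)-u(y,t)\bigr)K(x,y,t)\dd y .
\]
Throughout, $n\geq1$, $0<s<1$ and $p>2$. The kernel is measurable, symmetric in $x$ and $y$, and satisfies
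\[
\Lambda^{-1}|x-y|^{-n-sp}\le K(x,y,t)\le\Lambda|x-y|^{-n-sp}.
\]
The model is the fractional $p$-Laplacian $(-\Delta_p)^s$. For this operator, Tavakoli \cite{Tav} found integrability conditions on the right hand side which make solutions bounded and H\"older continuous. Our aim is to replace sufficient conditions by a pointwise description of the solution.

A solution of height $h$ spreads over a distance $r$ in the time $\tau=r^{sp}h^{2-p}$. Accordingly, we set
\[
h(r,\tau)=\Bigl(\frac{r^{sp}}{\tau}\Bigr)^{\frac1{p-2}},\qquad
\Gamma(x;y,r,\tau)=\frac{h(r,\tau)\,r^{sp}}{(r+|x-y|)^{n+sp}},\qquad
Q_t(y,r,\tau)=\overline B_r(y)\times[t-2\tau,t-\tau].
\]
We call the cell $Q_t(y,r,\tau)$ \emph{saturated} if its $\mu$-measure is at least $h(r,\tau)r^n$. The potential adds up the profiles $\Gamma$ of all saturated cells:
\begin{equation}\label{eq:potential}
\PP[\mu](x,t)=\int_0^\infty\!\!\int_0^\infty\!\!\int_{\R^n}\one_{\{\mu(Q_t(y,r,\tau))\ge h(r,\tau)r^n\}}\,\Gamma(x;y,r,\tau)\dd y\,\frac{\dd r}{r}\frac{\dd\tau}{\tau}.
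\end{equation}
For a measure $\nu$ on $\R^n$ we also use the corresponding quantity at a single time scale,
\begin{equation}\label{eq:slice}
P_\tau[\nu](x)=\int_0^\infty\!\!\int_{\R^n}\one_{\{\nu(\overline B_r(y))\ge h(r,\tau)r^n\}}\,\Gamma(x;y,r,\tau)\dd y\,\frac{\dd r}{r}.
\end{equation}

We now state the results. Let $\Bc$ be the class of bounded measurable functions on $\R^{n+1}$ with compact support, and let $\Bc_+$ consist of the nonnegative ones. For $f\in\Bc$, we denote by $u_f$ the weak solution of \eqref{eq:main} with right hand side $f$ which vanishes for large negative times; see Section \ref{sec:weak}.

\begin{theorem}\label{thm:pot}
There is a constant $C=C(n,s,p,\Lambda)$ such that, for every $f\in\Bc_+$,
\[
C^{-1}\,\PP[f]\le u_f\le C\,\PP[f]\qquad\text{everywhere in }\R^{n+1}.
\]
More generally, let $f_j\in\Bc_+$ be bounded in $L^1$ and converge weakly-$*$ to a measure $\mu$. If $u_{f_j}\to u$ almost everywhere, then
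\[
C^{-1}\,\PP[\mu]\le u\le C\,\PP[\mu]\qquad\text{almost everywhere in }\R^{n+1}.
\]
\end{theorem}

The second statement covers every solution obtained as a limit of nonnegative approximations (SOLA, cf.\ \cite{BG,KMS,AABP}). In particular, such a solution is bounded on an open set if and only if $\PP[\mu]$ is essentially bounded there.

\begin{corollary}\label{cor:data}
\emph{(a)} If $\mu=u_0\otimes\delta_{t=0}$, that is, if the initial datum is a finite measure $u_0\geq 0$, then $C^{-1}P_t[u_0](x)\le u(x,t)\le CP_t[u_0](x)$ for almost every $x\in\R^n$ and $t>0$.

\emph{(b)} Let $1\le q,\ell\le\infty$ and $\beta=1-\frac1\ell-\frac n{spq}>0$. If $f\in\Bc$ vanishes for $t<0$, then
\[
|u_f(x,t)|\le C(n,s,p,\Lambda,q,\ell)\bigl(t^\beta\|f\|_{L^\ell(\R;L^q(\R^n))}\bigr)^{1/(1+\frac{n(p-2)}{spq})}\qquad\text{for }t>0 .
\]
\end{corollary}

The second theorem concerns the Dirichlet problem in a bounded open set $\Oc\subset\R^{n+1}$, which need not be a cylinder. A boundary point is \emph{regular} if the Perron solution attains every bounded continuous exterior datum at that point (Definition \ref{def:perron}). Since the equation is not homogeneous, we need one capacity for each height $\omega>0$. For open sets $U$ and compact sets $F$ in $\R^{n+1}$, let
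\[
\capa_\omega(U)=\sup\Bigl\{\iint f: f\in\Bc_+,\ \supp f\subset U,\ \PP[f]\le\omega\Bigr\},\qquad
\capa_\omega(F)=\inf_{U\supset F}\capa_\omega(U).
\]

\begin{theorem}\label{thm:wiener}
Let $\Oc\subset\R^{n+1}$ be bounded and open. A point $(x_0,t_0)\in\partial\Oc$ is regular for $u_t+\Lc u=0$ if and only if, for every $\omega>0$,
\begin{equation}\label{eq:wiener}
\int_0^1\!\!\int_0^\infty\!\!\int_{\R^n}\one_{\{\capa_\omega(Q_{t_0}(y,r,\tau)\setminus\Oc)\ge h(r,\tau)r^n\}}\,\Gamma(x_0;y,r,\tau)\dd y\,\frac{\dd r}{r}\frac{\dd\tau}{\tau}=\infty .
\end{equation}
In particular, the set of regular points does not depend on the kernel $K$.
\end{theorem}

\begin{corollary}\label{cor:petr}
Let $R:(0,1]\to(0,\infty)$ be continuous and nondecreasing. The origin is a regular boundary point of $\{(x,t):-1<t<0,\ |x|<R(-t)\}$ if and only if $\int_0^1R(\tau)^{-sp}\dd\tau=\infty$.
\end{corollary}

\subsection{Known results}

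For the elliptic $p$-Laplacian, Kilpel\"ainen and Mal\'y \cite{KM} bounded solutions from both sides by the Wolff potential, and used this to complete the proof of the Wiener criterion. Nonlocal elliptic versions are due to Kuusi, Mingione and Sire \cite{KMS}, and to Kim, Lee and Lee \cite{KLL}. For linear nonlocal parabolic equations, two-sided bounds follow from the heat kernel estimates of Chen and Kumagai \cite{CK} and Duhamel's formula. The Wiener criterion for the heat equation was proved by Evans and Gariepy \cite{EG}.

Less is known for degenerate parabolic equations. For the local $p$-parabolic equation, Liskevich, Skrypnik and Sobol \cite{LSS} proved an upper bound by a parabolic nonlinear potential. Regular points are characterized in cylinders by the elliptic Wiener criterion, and in general open sets by families of barriers \cite{KL,BBGP}.

For the nonlocal equation with zero right hand side, H\"older continuity was proved in \cite{BLS,Liao}. More recent interior results include Lipschitz and gradient estimates \cite{JSU,GJS} and an intrinsic Harnack inequality \cite{Pra}. V\'azquez \cite{Vaz} constructed the self-similar fundamental solution of the model equation and showed that it decays like $|x|^{-n-sp}$.

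\subsubsection{Comparison with earlier results}

\emph{Potential estimates.} To our knowledge, matching upper and lower bounds for general time-dependent measures were not known for a degenerate parabolic equation of $p$-Laplace type, local or nonlocal. For a Dirac mass, Corollary \ref{cor:data}(a) recovers the profile of \cite{Vaz} and extends it to measurable kernels. The boundedness result \cite[Theorem 1.1]{Tav}, which is local, assumes $\ell\ge p'$ together with $q\ge(p_s^\star)'$ if $sp<n$, and with $\frac1\ell+\frac1q<1$ if $sp\ge n$. Corollary \ref{cor:data}(b) shows that in the whole space the scaling condition $\beta>0$ suffices.

\emph{Boundary regularity.} We know of no earlier necessary and sufficient capacitary criterion for such equations in general space-time sets. The answer differs from the local one. For the local equation with $p>2$, the vertex of $\{|x|<(-t)^{1/p}\}$ is irregular \cite{BBG}. By Corollary \ref{cor:petr}, the vertex of $\{|x|<(-t)^{1/(sp)}\}$ is regular here. Our arguments use nonlocality and $p>2$ in an essential way, and we make no claim about the limits $s\to1$ or $p\to2$.

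\emph{Methods.} Building the solution from one increment per scale is the idea of \cite{KM}; our scales are scales of time. The relation between mass, radius and time is the one familiar from \cite{DH}. The test functions in Section \ref{sec:local} are of the type introduced in \cite{BG}. The use of the nonlocal term as a source follows \cite{CCV}, and tails integrated in time appear in \cite{KW}. The capacity is modelled on that of \cite{KKKP}.

\subsection{Plan of the paper}

Section \ref{sec:prelim} collects notation and the properties of $P_\tau$. Section \ref{sec:local} contains local estimates for subsolutions. The upper and lower bounds of Theorem \ref{thm:pot} are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and Theorem \ref{thm:wiener} in Section \ref{sec:wiener}. Appendix A justifies the test functions and the comparison principle.

\section{Preliminaries}\label{sec:prelim}

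\subsection{Notation}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n,s,p,\Lambda$. We write $J_p(a)=|a|^{p-2}a$ and $D\varphi=\varphi(x)-\varphi(y)$, and set
\[
\Ec(u,\varphi)=\iint_{\R^n\times\R^n}J_p(Du)\,D\varphi\,K\dd x\dd y,\qquad w(y)=(1+|y|)^{-n-sp}.
\]
The following exponents are fixed:
\[
\sigma=\frac{sp}n,\qquad\varepsilon=\frac s{2n},\qquad m=(1+\varepsilon)(p-1),\qquad\gamma=\frac{sp}{2(p-1)},\qquad\kappa=sp+n(p-2).
\]
Note that $p-1+\sigma-\varepsilon=m+\sigma/2$. We abbreviate $h_r=h(r,1)$.

\emph{Rescaling with length $R$ and height $\lambda$} means replacing $u$, after a translation, by $\lambda^{-1}u(Rx,R^{sp}\lambda^{2-p}t)$. This preserves the class of kernels and divides masses by $\lambda R^n$. It maps saturated cells to saturated cells, and it transforms the potentials in the same way as $u$.

Since $h(r,\tau)r^{sp}=\tau h(r,\tau)^{p-1}$, integration in $y$ and then in $r$ gives, for $\lambda,R>0$,
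\begin{equation}\label{eq:Gamma}
\iint_{\{h(r,\tau)\le\lambda\}}\Gamma\dd y\,\frac{\dd r}r\le C_0\lambda,\qquad
\iint_{\{h(r,\tau)\le\lambda,\ r+|x-y|\ge R\}}\Gamma\dd y\,\frac{\dd r}r\le C\,\frac{\tau\lambda^{p-1}}{R^{sp}} .
\end{equation}
Also, $h(r,\tau)r^n\le M$ is equivalent to $h(r,\tau)\le M^{sp/\kappa}\tau^{-n/\kappa}$. Hence
\begin{equation}\label{eq:largetau}
\int_{\tau_0}^\infty\iint_{\{h(r,\tau)r^n\le M\}}\Gamma\dd y\,\frac{\dd r}r\frac{\dd\tau}\tau\le CM^{sp/\kappa}\tau_0^{-n/\kappa}.
\end{equation}

\subsection{Pointwise inequalities}

Let $\Phi(a)=1-(1+a)^{-\varepsilon}$ for $a\ge0$. If $a>b\ge0$, then $\Phi(a)-\Phi(b)\ge\varepsilon(a-b)(1+a)^{-1-\varepsilon}$. By Young's inequality, for $d\ge0$ and $0<\vartheta<1$,
\begin{equation}\label{eq:young}
(a-b)^{p-1}d\le\vartheta(a-b)^{p-1}\bigl(\Phi(a)-\Phi(b)\bigr)+C\vartheta^{1-p}(1+a)^md^p .
\end{equation}
Let $\zeta_1,\zeta_2\ge0$ and $\zeta=\max\{\zeta_1,\zeta_2\}$. Then
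$\zeta_1^p\Phi(a)-\zeta_2^p\Phi(b)\ge\zeta^p(\Phi(a)-\Phi(b))-p\zeta^{p-1}|\zeta_1-\zeta_2|$.
Taking $d=p|\zeta_1-\zeta_2|/\zeta$ in \eqref{eq:young}, we obtain
\begin{equation}\label{eq:cutoff}
(a-b)^{p-1}\bigl(\zeta_1^p\Phi(a)-\zeta_2^p\Phi(b)\bigr)\ge\tfrac12\zeta^p(a-b)^{p-1}\bigl(\Phi(a)-\Phi(b)\bigr)-C(1+a)^m|\zeta_1-\zeta_2|^p .
\end{equation}

\subsection{Functional inequalities}

The first lemma takes the place of the Sobolev inequality. For $a:G\to[0,\infty)$, put
\[
\mathcal D(a;G)=\iint_{G\times G}\frac{|Da|^{p-1}|D\Phi(a)|}{|x-y|^{n+sp}}\dd x\dd y .
\]

\begin{lemma}\label{lm:sob}
Let $G=\R^n$, or $G=B_r$ with $r\ge1$, and let $\int_G(a-1)_+\le Y$. If $G$ is a ball, assume that $Y$ is smaller than a suitable dimensional constant. Then, for $N\ge3$,
\[
\int_{G\cap\{a>N\}}(1+a)^m\dd x\le CN^{-\sigma/2}\,Y^\sigma\,\mathcal D(a;G).
\]
\end{lemma}

\begin{proof}
Let $\alpha\ge1$. The set $\{a>1+\alpha\}$ has measure at most $Y/\alpha$. Take $\rho^n=C(n)Y/\alpha$; when $G$ is a ball, our assumption gives $\rho\le1$. For every $x\in G$, we then have $a\le1+\alpha$ on a subset of $G\cap B_\rho(x)$ of measure at least $c\rho^n$. If $a(x)>1+2\alpha$ and $y$ lies in this subset, then $|Da|\ge\alpha$ and $|D\Phi(a)|\ge c\alpha^{-\varepsilon}$. Therefore
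\[
|\{a>1+2\alpha\}|\le C\rho^{sp}\alpha^{1-p+\varepsilon}\mathcal D(a;G)=CY^\sigma\alpha^{-m-\sigma/2}\mathcal D(a;G).
\]
Integrating the distribution function proves the claim.
\end{proof}

We call a pair $(y,r)$ saturated for $\nu$ at time $\tau$ if it contributes to \eqref{eq:slice}.

\begin{lemma}\label{lm:P}
Let $\nu,\nu_1,\dots,\nu_N$ be finite nonnegative measures on $\R^n$, and let $P=P_\tau[\nu]$.
\begin{enumerate}
\item[(i)] $P_\tau[\sum_i\nu_i]\le\sum_iP_\tau[N\nu_i]$. If $A^{-1}\le\tau'/\tau\le A$, then $P_{\tau'}[A\nu]\le C(A)P_\tau[\nu]$.
\item[(ii)] $P(y)\le C_0h(r,\tau)+(1+|x-y|/r)^{n+sp}P(x)$ for all $x,y\in\R^n$ and $r>0$.
\item[(iii)] If $P(x)\le h(R,\tau)$, then
\[
\nu(B_R(x))\le Ch(R,\tau)R^n\qquad\text{and}\qquad\tau\int_{\R^n}\frac{P(y)^{p-1}}{(R+|x-y|)^{n+sp}}\dd y\le Ch(R,\tau).
\]
\item[(iv)] $\int_{\R^n}P\dd x\le C\nu(\R^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
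We may assume $\tau=1$. Let $S_r(\nu)$ be the set of those $y$ for which $(y,r)$ is saturated.

(i) The first claim holds because $S_r(\sum\nu_i)\subset\bigcup S_r(N\nu_i)$. For the second, the identity $P_{\lambda}[\nu]=\lambda^{-1/(p-2)}P_1[\lambda^{1/(p-2)}\nu]$ allows us to take $\tau'=1$. Let $y\in S_r(A\nu)$ and $\delta\in(0,1)$. By a covering, some ball $B'\subset B_{2r}(y)$ of radius $\delta r/2$ has $\nu(B')\ge c\delta^nA^{-1}h_rr^n$. For $\delta=\delta(A)$ small, this is at least $h_{\delta r}(\delta r)^n$, so $B'\subset S_{\delta r}(\nu)$. Thus
\[
\one_{S_r(A\nu)}(y)\le C(A)\fint_{B_{2r}(y)}\one_{S_{\delta r}(\nu)}\dd y' .
\]
For $|y-y'|<2r$, the quantities $\Gamma(x;y,r,1)$ and $\Gamma(x;y',\delta r,1)$ are comparable. The claim follows from Fubini's theorem.

(ii) The radii $r'\le r$ contribute at most $C_0h_r$ to $P(y)$, by \eqref{eq:Gamma}. For $r'>r$, use $r'+|x-z|\le(1+|x-y|/r)(r'+|y-z|)$.

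(iii) By rescaling, assume $x=0$, $R=1$ and $P(0)\le1$. Let $M=\nu(B_1)$. Then $B_{r/2}\subset S_r(\nu)$ for $2\le r\le M^{(p-2)/\kappa}$. These pairs contribute at least $c\int h_r\dd r/r$, taken over that range, to $P(0)$. Hence $M\le C$.

For the second estimate, fix $\varrho\ge1$ and write $P=P'+P''$, where $P'$ comes from the pairs $(z,r)$ with $r+|z|\le4\varrho$. On $B_\varrho$ we have $P''\le CP(0)\le C$. Let
\[
I_z=\{r:z\in S_r(\nu),\ r+|z|\le4\varrho\},\qquad G(z)=\int_{I_z}h_r\frac{\dd r}r .
\]
For $\psi\ge0$ we have $\int P'\psi\le C\int G\,\mathcal M\psi$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. By duality, $\|P'\|_{L^{p-1}}\le C\|G\|_{L^{p-1}}$. Every measurable $I\subset(0,\infty)$ satisfies $|I|^{p-1}\le(p-1)\int_Ih^{p-2}\dd h$. After the substitution $h=h_r$, this gives $G(z)^{p-1}\le C\int_{I_z}h_r^{p-1}\dd r/r$. Consequently,
\[
\varrho^{-n-sp}\int_{B_\varrho}P^{p-1}\le C\varrho^{-sp}+C\varrho^{-n-sp}\iint_{\{z\in S_r(\nu),\ r+|z|\le4\varrho\}}h_r^{p-1}\dd z\,\frac{\dd r}r .
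\]
Summing over $\varrho=1,2,4,\dots$, we get $\int P^{p-1}w\le C+CP(0)\le C$.

(iv) For each $y\in\bigcup_rS_r(\nu)$, choose a saturated radius $r(y)$ which exceeds half of the supremum of all such radii. Then $\int P\le C\int h_{r(y)}\dd y$. By Vitali's lemma there are disjoint balls $\overline B_{r_i}(y_i)$, with $r_i=r(y_i)$, such that each of these points $y$ lies in some $B_{5r_i}(y_i)$ with $r(y)\le2r_i$. Hence $\int P\le C\sum_ih_{r_i}r_i^n\le C\nu(\R^n)$.
\end{proof}

\subsection{Weak solutions}\label{sec:weak}

Let $v$ be bounded on $\R^{n+1}$, and of class $L^p_tW^{s,p}_x$ locally in an open set $\Oc$. We say that $v_t+\Lc v\ge f$ weakly in $\Oc$ if
\[
-\iint v\varphi_t\dd x\dd t+\int\Ec(v,\varphi)\dd t\ge\iint f\varphi\dd x\dd t\qquad\text{for all }0\le\varphi\in C_c^\infty(\Oc).
\]
The reverse inequality and the equation are understood in the same way.

For $f\in\Bc$, the theory of monotone operators \cite[Chapter 2]{Lions} gives a unique weak solution
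\[
u_f\in C(\R;L^2(\R^n))\cap L^p_{\rm loc}(\R;W^{s,p}(\R^n))
\]
which vanishes for large negative $t$. The same holds for the problem in a ball with zero exterior values, and when a monotone Lipschitz absorption term is added. Testing with truncations of differences gives the usual comparison principle, and the estimates
\begin{equation}\label{eq:contr}
\|u_f(t)-u_g(t)\|_{L^q(\R^n)}\le\int_{-\infty}^t\|f(t')-g(t')\|_{L^q(\R^n)}\dd t',\qquad q\in\{1,\infty\}.
\end{equation}

We need one regularity result. It follows from \cite[Theorem 1.1 and Proposition 2.1]{Liao}.

\begin{theorem}\label{thm:liao}
Let $|u|\le\omega$ in $\R^n\times I$, and let $u\in C(I;L^2(B))\cap L^p(I;W^{s,p}(B))$ solve $u_t+\Lc u=0$ in $B\times I$. On each compactly contained cylinder, $u$ is H\"older continuous. Its H\"older norm and its $L^p_tW^{s,p}_x$ norm there are bounded in terms of $n,s,p,\Lambda,\omega$ and the two cylinders.
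\end{theorem}

By \eqref{eq:contr}, removing $f$ after the time $t_1$ changes $u_f(t)$ by at most $(t-t_1)\|f\|_{L^\infty}$. Theorem \ref{thm:liao} therefore shows that $u_f$ is continuous in $\R^{n+1}$.

\begin{definition}\label{def:perron}
Let $\Oc\subset\R^{n+1}$ be bounded and open, and let $g$ be bounded and continuous on $\R^{n+1}$. The upper class $\mathcal U_g$ consists of the bounded Borel functions $v$ on $\R^{n+1}$ such that
\begin{itemize}
\item $v$ is continuous in $\Oc$, and $v_t+\Lc v\ge0$ weakly in $\Oc$;
\item $v\ge g$ outside $\Oc$, and $\liminf_{\Oc\ni\xi\to\xi'}v(\xi)\ge g(\xi')$ for every $\xi'\in\partial\Oc$.
\end{itemize}
The Perron solution is $\overline Hg=\inf\mathcal U_g$. A point $\xi_0\in\partial\Oc$ is \emph{regular} if $\overline Hg(\xi)\to g(\xi_0)$ as $\Oc\ni\xi\to\xi_0$, for every such $g$.
\end{definition}

In Appendix A we check the comparison principle
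\begin{equation}\label{eq:comp}
v\in\mathcal U_g,\quad\tilde v\in\mathcal U_{-g}\qquad\Longrightarrow\qquad-\tilde v\le v\quad\text{in }\Oc .
\end{equation}
The proof of Theorem \ref{thm:wiener} applies without change to any larger upper class for which \eqref{eq:comp} holds.

\section{Local estimates for subsolutions}\label{sec:local}

Put $c_0=2^{-n-sp}\Lambda^{-1}$, so that $K(x,y,t)\ge c_0w(y)$ for $x\in B_2$. In this section, $I=(t_1,t_2)$ has length at most $2$, and $z=\pm u_F+G(t)$ with $F\in\Bc$ and $G$ Lipschitz. We assume that
\begin{equation}\label{eq:sub}
z_t+\Lc z\le f+c_0\int_{\R^n}z_-(y,t)^{p-1}w(y)\dd y\qquad\text{in }B_2\times I
\end{equation}
for some $f\in\Bc_+$. The last term is needed only in Lemma \ref{lm:step}. We set
\[
\Tc(t)=\int_{\R^n}z_+(y,t)^{p-1}w(y)\dd y,\qquad\Nc(z)=\int_I\Bigl(\int_{B_2}z_+^m\dd x+\Tc(t)^{1+\varepsilon}\Bigr)\dd t .
\]
The quantity $\Nc$ is homogeneous of degree $m$.

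\begin{lemma}\label{lm:energy}
Let $k\ge0$, $0<\eta\le1$ and $1\le r<R\le2$. Let $\chi:\overline I\to[0,1]$ be Lipschitz and nondecreasing. Put $A(t)=B_R\cap\{z(t)>k\}$ and
\begin{align*}
Y={}&\chi(t_1)\int_{B_R}(z(t_1)-k)_++\iint_{B_R\times I}f+(R-r)^{-n-sp}\int_{\{\chi>0\}}|A(t)|\,\Tc(t)\dd t\\
&+\bigl(\|\chi'\|_{L^\infty}+\eta^{p-1-m}(R-r)^{-p}\bigr)\int_{\{\chi>0\}}\int_{A(t)}(1+z-k)^m\dd x\dd t .
\end{align*}
Then $\int_{B_r}(z(t)-k-\eta)_+\le CY$ whenever $\chi(t)=1$. If $Y\le c\eta$, then also
\[
\int_{\{\chi=1\}}\int_{B_r\cap\{z>k+3\eta\}}(1+z-k)^m\dd x\dd t\le C\eta^{1-p-\sigma}Y^{1+\sigma}.
\]
\end{lemma}

\begin{proof}
Let $a=(z-k)_+/\eta$. Take a cutoff function $\zeta$ supported in $B_{(r+R)/2}$, with $\zeta=1$ on $B_r$ and $|\nabla\zeta|\le4/(R-r)$. We test \eqref{eq:sub} with $\chi\psi$, where $\psi=\zeta^p\Phi(a)\le1$. The time derivative produces $\chi\zeta^p\partial_t\Theta$, where $\Theta=\eta\int_0^a\Phi$ satisfies
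\[
\Phi(1)(z-k-\eta)_+\le\Theta\le(z-k)_+ .
\]
If $z(x)>k\ge z(y)$, then $J_p(Dz)\ge\eta^{p-1}J_p(Da)+z_-(y)^{p-1}$, because $p>2$. Hence
\[
\Ec(z,\psi)\ge\eta^{p-1}\Ec(a,\psi)+c_0\int\psi\dd x\int z_-^{p-1}w\dd y ,
\]
and the last term absorbs the last term of \eqref{eq:sub}.

On $B_R\times B_R$ we apply \eqref{eq:cutoff}. For $x\in\supp\zeta$ and $y\notin B_R$, we use
\[
\eta^{p-1}J_p(Da)\psi(x)\ge-z_+(y)^{p-1}\one_{A(t)}(x),\qquad K\le C(R-r)^{-n-sp}w(y).
\]
Together these give
\[
\eta^{p-1}\Ec(a,\psi)\ge c\eta^{p-1}\mathcal D(a;B_r)-\frac{C\eta^{p-1}}{(R-r)^p}\int_{A(t)}(1+a)^m-\frac{C|A(t)|\Tc(t)}{(R-r)^{n+sp}} .
\]
On $A(t)$ we have $1+z-k\le1+a\le(1+z-k)/\eta$. It follows that
\[
\sup_{\{\chi=1\}}\eta\int_{B_r}(a-1)_+\dd x+\eta^{p-1}\int_{\{\chi=1\}}\mathcal D(a;B_r)\dd t\le CY .
\]
This proves the first claim. The second follows from Lemma \ref{lm:sob} with $N=3$.
\end{proof}

\begin{lemma}\label{lm:DG}
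There is a constant $\varepsilon_0=\varepsilon_0(n,s,p,\Lambda)>0$ with the following properties.
\begin{enumerate}
\item[(a)] If $\int_{B_2}z_+(t_1)+\iint_{B_2\times I}f+|I|+\Nc(z)\le Y\le\varepsilon_0$, then $\iint_{B_1\times I}(z-\frac14)_+^m\le CY^{1+\sigma}$.
\item[(b)] If $f=0$ and $\Nc(z)\le\varepsilon_0$, then $z\le1$ in $B_1\times(t_1+\frac14,t_2]$. If in addition $z(t_1)\le0$ in $B_2$, then $z\le1$ in $B_1\times\overline I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{lm:energy} with $k=0$, $\eta=\frac1{12}$, $r=1$, $R=2$ and $\chi=1$, and use $\Tc\le1+\Tc^{1+\varepsilon}$.

For (b), let
\[
k_j=1-2^{-j-1},\qquad\eta_j=\tfrac13(k_{j+1}-k_j),\qquad r_j=1+2^{-j},\qquad I_j=(t_1+\tfrac14-2^{-j-2},t_2).
\]
Let $\chi_j$ vanish before $I_j$ and equal $1$ on $I_{j+1}$, with $\chi_j'\le2^{j+3}$. If $z(t_1)\le0$ in $B_2$, take $I_j=I$ and $\chi_j=1$ instead. Let $Y_j$ be the quantity $Y$ for the parameters $k_j,\eta_j,r_{j+1},r_j,\chi_j$. Put
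\[
A_j(t)=B_{r_j}\cap\{z(t)>k_j\},\qquad X_j=\int_{I_j}\int_{A_j(t)}(1+z-k_j)^m\dd x\dd t .
\]
As long as $Y_j\le c\eta_j$, Lemma \ref{lm:energy} gives
\[
\sup_{I_{j+1}}|A_{j+1}(t)|\le C^{j+1}Y_j,\qquad X_{j+1}\le C^{j+1}Y_j^{1+\sigma}.
\]
By H\"older's inequality and $\Nc(z)\le1$,
\[
\int_{I_{j+1}}|A_{j+1}|\,\Tc\dd t\le\Bigl(\sup_{I_{j+1}}|A_{j+1}|\Bigr)^{\frac1{1+\varepsilon}}X_{j+1}^{\frac\varepsilon{1+\varepsilon}} .
\]
Therefore $Y_{j+1}\le C^{j+1}Y_j^{1+\sigma\varepsilon/(1+\varepsilon)}$. Since $k_0=\frac12$, we also have $Y_0\le C\varepsilon_0^{1/(1+\varepsilon)}$. For $\varepsilon_0$ small, induction gives $Y_j\le b^{-j}Y_0$ with some $b\ge2$, and so the condition $Y_j\le c\eta_j$ persists. Thus $X_j\to0$, and the claim follows from the continuity of $z$.
\end{proof}

\section{The upper bound}\label{sec:upper}

We first treat a single time scale. Consider a function $H=P_\tau[\tilde\nu]+\eta$, where $\tilde\nu$ is a finite measure and $\eta>0$. Define the radius $\rho(x)$ by $h(\rho(x),\tau)=H(x)$. Lemma \ref{lm:P}(ii) holds with $H$ in place of $P$, and gives
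\begin{equation}\label{eq:slow}
H\le C(N)h(R,\tau)\ \text{ in }B_{NR}(x)\ \text{ if }R\ge\rho(x),\qquad C_1^{-1}H(x)\le H\le C_1H(x)\ \text{ in }\overline B_{\rho(x)}(x).
\end{equation}
For the lower bound here, exchange $x$ and $y$ in that lemma and choose $r$ with $C_0h(r,\tau)=H(x)/2$.

By \eqref{eq:slow}, if $|y-y'|<c\rho(y')$, then $\rho(y)$ and $\rho(y')$ are comparable and $y'\in B_{\rho(y)}(y)$. Fubini's theorem then shows that, for $\varphi\ge0$ and $R\ge\rho(x)$,
\begin{equation}\label{eq:avg}
\int_{B_R(x)}\varphi\le C\int_{B_{CR}(x)}\Bigl(\fint_{B_{\rho(y)}(y)}\varphi\Bigr)\dd y .
\end{equation}

\begin{proposition}\label{prop:slab}
There is a constant $A=A(n,s,p,\Lambda)\ge1$ with the following property. Let $f\in\Bc_+$, $b\ge0$, $z=u_f-b$ and $\tau/2\le t_2-t_1\le\tau$. Put $\nu=\int_{t_1}^{t_2}f\dd t$. Let $\tilde\nu\ge A(z_+(t_1)+\nu)$ be a finite measure, and let $H$ and $\rho$ be as above. Then
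\begin{equation}\label{eq:slab}
\int_{B_{\rho(x)}(x)}\bigl(z(y,t_2)-H(x)\bigr)_+\dd y\le\nu\bigl(B_{2\rho(x)}(x)\bigr)\qquad\text{for every }x\in\R^n .
\end{equation}
\end{proposition}

\begin{proof}
For $t\in[t_1,t_2]$, let
\[
Z(t)=\sup_{x\in\R^n}\frac1{H(x)}\Bigl(\frac1\tau\int_{t_1}^t\fint_{B_{\rho(x)}(x)}z_+^m\Bigr)^{1/m}.
\]
Since $z$ is bounded and $H\ge\eta$, the function $Z$ is continuous, and $Z(t_1)=0$. We show that, for a small constant $\delta$, the bound $Z(t)\le\delta$ implies $Z(t)\le\delta/2$.

\textbf{Step 1}: The tail. Assume $Z(t)\le\delta$ and fix $x$. Rescale around $x$ with length $\rho(x)$ and height $H(x)$. Then $x=0$ and $\tau=H(0)=\rho(0)=1$. Let $I=(t_1,t)$ and $\Psi(y,\cdot)=\fint_{B_{\rho(y)}(y)}z_+^m$, so that $\int_I\Psi(y,\cdot)\le\delta^mH(y)^m$. By \eqref{eq:avg} and \eqref{eq:slow},
\[
\iint_{B_2\times I}z_+^m\le C\delta^m .
\]
Next, apply \eqref{eq:avg} to $\varphi=z_+^{p-1}$, multiply by $R^{-n-sp}$ and sum over $R=1,2,4,\dots$. With Jensen's inequality, this gives $\Tc\le C\int\Psi(y,\cdot)^{1/(1+\varepsilon)}w(y)\dd y$. Minkowski's inequality and Lemma \ref{lm:P}(iii) now yield
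\[
\|\Tc\|_{L^{1+\varepsilon}(I)}\le C\delta^{p-1}\int_{\R^n}H^{p-1}w\dd y\le C\delta^{p-1}.
\]
Thus, with a constant independent of $A$ and $\delta$,
\begin{equation}\label{eq:Nsmall}
\Nc(z)\le C\delta^m .
\end{equation}

\textbf{Step 2}: The improvement. Lemma \ref{lm:P}(iii) also gives $\int_{B_2}z_+(t_1)+\nu(B_2)\le C/A$. Choose $A=\delta^{1-p}$, and rescale once more, with length $1$ and height $\delta$. The new function $\tilde z$ is defined on an interval $\tilde I$ of length at most $\delta^{p-2}$. It satisfies the hypothesis of Lemma \ref{lm:DG}(a) with $Y=C\delta^{p-2}$. Therefore, for $\delta$ small,
\[
\frac1\delta\Bigl(\int_I\fint_{B_1}z_+^m\Bigr)^{1/m}=\Bigl(\delta^{2-p}\int_{\tilde I}\fint_{B_1}\tilde z_+^m\Bigr)^{1/m}\le\frac14+C\delta^{\sigma(p-2)/m}\le\frac12 .
\]
Since $x$ was arbitrary, $Z(t)\le\delta/2$. By continuity, $Z(t_2)\le\delta$, and \eqref{eq:Nsmall} holds on $(t_1,t_2)$ around every point. We fix $\delta$ so small that the right hand side of \eqref{eq:Nsmall} is also at most $\varepsilon_0$.

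\textbf{Step 3}: Removing the source. Let $f'$ be obtained from $f$ by setting it equal to zero on $B_{2\rho(x)}(x)\times(t_1,t_2)$, and let $z'=u_{f'}-b$. Then $z'\le z$, so $z'$ also satisfies \eqref{eq:Nsmall}. Lemma \ref{lm:DG}(b) gives $z'(t_2)\le H(x)$ in $B_{\rho(x)}(x)$. By \eqref{eq:contr}, $\|z(t_2)-z'(t_2)\|_{L^1}\le\nu(B_{2\rho(x)}(x))$, and \eqref{eq:slab} follows.
\end{proof}

To pass from one time scale to the next, we subtract a constant comparable to $H(0)$. What remains is then almost entirely located away from the origin, and it has little effect there in a much shorter time.

\begin{proposition}\label{prop:upper}
For every $f\in\Bc_+$, we have $u_f\le C\,\PP[f]$ in $\R^{n+1}$.
\end{proposition}

\begin{proof}
It suffices to consider the point $(0,0)$. By \eqref{eq:contr} with $q=\infty$ and the monotonicity of $\PP$, we may assume that $f=0$ for $t>-\tau_*$, for some $\tau_*>0$. Choose $\tau_0$ so that $f=0$ for $t<-\tau_0$. Let $\theta\in(0,\frac12)$ be small, and put
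\[
\tau_k=\theta^k\tau_0,\qquad\nu_k=\int_{-\tau_k}^{-\tau_{k+1}}f\dd t,\qquad N=\theta^{-2-\frac{n(p-1)}{sp}} .
\]
Fix $\eta>0$. Starting from $b_0=0$, define
\[
g_k=(u_f(-\tau_k)-b_k)_+,\quad H_k=P_{\tau_k}[A(g_k+N\nu_k)]+2^{-k}\eta,\quad d_k=H_k(0),\quad b_{k+1}=b_k+C_1d_k,
\]
with $C_1$ from \eqref{eq:slow}. We claim that, for a suitable $\theta=\theta(n,s,p,\Lambda)$,
\begin{equation}\label{eq:claim}
P_{\tau_{k+1}}[2Ag_{k+1}](0)\le\tfrac12d_k .
\end{equation}

Rescale so that $\tau_k=d_k=1$, and write $H=H_k$ and $g=g_{k+1}$. Then $H\le C_1$ in $\overline B_1$. By Lemma \ref{lm:P}(iii), $\nu_k(B_{2\rho(y)}(y))\le CN^{-1}H(y)\rho(y)^n$. Proposition \ref{prop:slab} therefore gives
\begin{equation}\label{eq:gmass}
\int_{B_r(y)}g\le CH(y)\bigl(r^n\one_{\{|y|>1\}}+N^{-1}\rho(y)^n\bigr)\qquad\text{for }r\le\rho(y).
\end{equation}
Here and in the rest of the proof of \eqref{eq:claim}, the constants do not depend on $\theta$. For $r>\rho(y)$, we combine \eqref{eq:gmass} with \eqref{eq:avg} and \eqref{eq:slow} to get
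\[
\int_{B_r(y)}g\le Ch(r,1)r^n=C\theta^{\frac1{p-2}}h(r,\theta)r^n .
\]

Let $(y,r)$ be saturated for $2Ag$ at time $\theta$, and let $h=h(r,\theta)$. If $\theta$ is small, the last estimate forces $r\le\rho(y)$. Suppose that $h\ge\theta H(y)$. Then $(r/\rho(y))^{sp}=\theta(h/H(y))^{p-2}\ge\theta^{p-1}$. By \eqref{eq:gmass} and the choice of $N$,
\[
h\le CH(y)\bigl(\one_{\{|y|>1\}}+\theta^2\bigr).
\]
For $|y|\le1$ and $\theta$ small, this contradicts $h\ge\theta H(y)$. So every saturated pair satisfies $h\le C_1\theta$ if $|y|\le1$, and $h\le CH(y)$ if $|y|>1$. Now \eqref{eq:Gamma}, the identity $hr^{sp}=\theta h^{p-1}$ and Lemma \ref{lm:P}(iii) give
\[
P_\theta[2Ag](0)\le C\theta+C\theta\int_{\{|y|>1\}}\frac{H(y)^{p-1}}{|y|^{n+sp}}\dd y\le C\theta .
\]
This proves \eqref{eq:claim}, and we fix $\theta$ accordingly.

By \eqref{eq:claim} and Lemma \ref{lm:P}(i),
\[
d_{k+1}\le\tfrac12d_k+CP_{\tau_{k+1}}[\nu_{k+1}](0)+2^{-k-1}\eta .
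\]
Since $g_0=0$, it follows that $\sum d_k\le C\sum P_{\tau_k}[\nu_k](0)+C\eta$. Choose $j$ with $\tau_j<\tau_*$, and apply Proposition \ref{prop:slab} on $(-\tau_j,0)$, where $f=0$. This gives $u_f(0,0)\le b_j+d_j\le C\sum d_k$. Letting $\eta\to0$, we obtain
\[
u_f(0,0)\le C\sum_kP_{\tau_k}[\nu_k](0).
\]

Finally, let $\mu_\tau=\int_{-2\tau}^{-\tau}f\dd t$, so that $\PP[f](0,0)=\int_0^\infty P_\tau[\mu_\tau](0)\dd\tau/\tau$. For each $a\in[1,2]$, the measure $\nu_k$ is dominated by the sum of the $\mu_{a2^i}$ with $\tau_{k+1}/2\le a2^i\le\tau_k$. The number of terms is bounded, and each $i$ occurs for a bounded number of $k$. By Lemma \ref{lm:P}(i),
\[
u_f(0,0)\le C\sum_{i\in\mathbb Z}P_{a2^i}[\mu_{a2^i}](0).
\]
Integration with respect to $\dd a/a$ completes the proof.
\end{proof}

\section{The lower bound}\label{sec:lower}

We prove the lower bound in a form which applies both to sources and to obstacles. The second case is used in Section \ref{sec:wiener}. The reference point is again $(0,0)$.

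\begin{definition}\label{def:charged}
Let $F\in\Bc_+$ and $b\ge0$. A triple $(y,r,\tau)$ is \emph{charged for $u_F$ at height $b$} if there is $f\in\Bc_+$ with
\[
\supp f\subset B_{2r}(y)\times(-3\tau,-\tfrac34\tau),\qquad\iint f\ge\tfrac12h(r,\tau)r^n,
\]
such that either $f\le F$, or $u_F\ge b+u_f$ on $\{f>0\}$.
\end{definition}

A triple which is charged at height $b$ is charged at all smaller heights.

\begin{lemma}\label{lm:plateau}
There is $\eta_*>0$ with the following property. Let $(0,1,1)$ be charged for $u_F$ at height $b$. Assume that $v=u_F-b$ satisfies $v\ge-\eta_*(1+|x|)^\gamma$ in $\R^n\times[-3,-\frac12]$. Then
\[
\fint_{B_4}v_+(x,t)\dd x\ge c\qquad\text{for }-\tfrac34<t<-\tfrac12 .
\]
\end{lemma}

\begin{proof}
Let $f$ be as in Definition \ref{def:charged}. Let $f'\le f$ be the multiple of $f$ with mass $M$, where $M\le\frac12$ will be chosen. Let $V$ solve $V_t+\Lc V=f'$ in $B_4\times(-3,-\frac12)$, with zero initial and exterior values. Then $0\le V\le u_f$.

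\textbf{Step 1}: A small mass stays in the ball. Put $a=V/M$. We have $\int a(t)\le1$, and testing with $\Phi(a)$ gives $\int\mathcal D(a;\R^n)\dd t\le CM^{2-p}$. By Lemma \ref{lm:sob}, for every $N\ge3$,
\begin{equation}\label{eq:Vm}
M^{p-2}\int_{-3}^{-1/2}\!\!\int_{B_4}(1+a)^m\le CM^{p-2}N^m+CN^{-\sigma/2}.
\end{equation}
Take a cutoff function $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$. By \eqref{eq:young} with $d=|D\zeta|$,
\[
\frac1M\int_{-3}^{-1/2}|\Ec(V,\zeta)|\dd t\le C\vartheta+C\vartheta^{1-p}\bigl(M^{p-2}N^m+N^{-\sigma/2}\bigr).
\]
We choose $\vartheta$, then $N$, and then $M$, so that the right hand side is at most $\frac12$. Testing the equation with $\zeta$ gives $\int V(t)\zeta\ge M/2$ for $t\in(-\frac34,-\frac12)$.

\textbf{Step 2}: Comparison with $v$. The function $\tilde v=v+6^\gamma\eta_*$ is nonnegative in $B_5$. Hence $e=V-\tilde v$ is nonpositive in $B_5\setminus B_4$, and in all of $B_5$ at $t=-3$. We test the difference of the two equations with $\psi=\one_{B_4}\min\{e_+/\delta,1\}$.

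The right hand sides contribute $(f'-F)\psi\le0$. Indeed, either $f'\le F$, or $V\le u_f\le v$ on $\{f>0\}$, and in the latter case $\psi$ vanishes there. The part of the nonlocal term over $B_5\times B_5$ is nonnegative, by monotonicity. If $\psi(x)>0$ and $y\notin B_5$, then $\tilde v(x)<V(x)$, and so
\[
J_p(\tilde v(x)-\tilde v(y))-J_p(V(x))\le C\eta_*\bigl(1+V(x)^{p-2}\bigr)(1+|y|)^{\gamma(p-1)} .
\]
Recall that $\gamma(p-1)<sp$. Letting $\delta\to0$ and using \eqref{eq:Vm}, we find $\int_{B_4}e_+(t)\le C\eta_*$. Thus $\int_{B_4}v_+(t)\ge M/2-C\eta_*\ge M/4$ for $\eta_*$ small.
\end{proof}

\begin{lemma}\label{lm:step}
There are constants $\eta_0,c_2\in(0,1)$ with the following property. Let $S$ be a measurable set of pairs $(y,r)$ with
\[
\iint_S\Gamma(0;y,r,1)\dd y\,\frac{\dd r}r=1,
\]
such that $(y,r,1)$ is charged for $u_F$ at height $b$ whenever $(y,r)\in S$. Assume that $v=u_F-b$ satisfies $v\ge-\eta_0(1+|x|)^\gamma$ in $\R^n\times[-3,\frac12]$. Then $v\ge c_2$ in $B_1\times[-\frac12,\frac12]$.
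\end{lemma}

\begin{proof}
\textbf{Step 1}: A lower bound for the tail. We show that
\begin{equation}\label{eq:taillow}
\int_{\R^n}v_+(y,t)^{p-1}w(y)\dd y\ge c_1\qquad\text{for }-\tfrac34<t<-\tfrac12,
\end{equation}
with $c_1$ independent of $\eta_0$, provided $\eta_0$ is small. Call $(y,r)\in S$ \emph{good} if $\eta_0(1+|y|+r)^\gamma\le\eta_*h_r$. For a good pair, we rescale around $y$ with length $r$ and height $h_r$. Lemma \ref{lm:plateau} then gives
\begin{equation}\label{eq:good}
\fint_{B_{4r}(y)}v_+(t)\ge ch_r .
\end{equation}

Suppose first that some pair in $S$ has $r\ge1+|y|$. This pair is good, since $r^\gamma\le h_r$. By \eqref{eq:good} and Jensen's inequality, $\int v_+^{p-1}w\ge cr^{-sp}h_r^{p-1}=ch_r\ge c$.

Otherwise, $r<1+|y|$ throughout $S$. By \eqref{eq:Gamma}, there is $r_0=r_0(n,s,p)$ such that the pairs with $r\le r_0$ contribute at most $\frac14$ to the integral over $S$. For $r>r_0$ we have $\Gamma(0;y,r,1)\le Ch_r^{p-1}w(y)$. Pairs which are not good satisfy $h_r\le C\eta_0(1+|y|)^\gamma$. Those with $r>r_0$ therefore contribute at most
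\[
C\eta_0^{p-1}\int_{\R^n}(1+|y|)^{\gamma(p-1)}w(y)\dd y\le\tfrac14 .
\]
For good pairs, \eqref{eq:good} gives $h_r\le C\mathcal M'v_+(y)$, where $\mathcal M'$ is the maximal operator over balls centred at $y$ of radius at most $4(1+|y|)$. Hence
\[
\frac12\le C\int(\mathcal M'v_+)^{p-1}w\le C\sum_{R=1,2,4,\dots}R^{-n-sp}\int\bigl(\mathcal M(v_+\one_{B_{5R}})\bigr)^{p-1}\le C\int v_+^{p-1}w ,
\]
by the maximal theorem in $L^{p-1}$. This proves \eqref{eq:taillow}.

\textbf{Step 2}: The tail as a source. For a small $\lambda>0$ and $t\in(-\frac34,\frac12)$, put
\[
G(t)=\lambda\min\{4t+3,1\}-3^\gamma\eta_0,\qquad z=G-v .
\]
Then $z(-\frac34)\le0$ in $B_2$, and $z_t+\Lc z\le4\lambda\one_{\{t<-1/2\}}$. Since $z_-\ge(v-\lambda)_+$, estimate \eqref{eq:taillow} gives
\[
\int z_-^{p-1}w\ge2^{2-p}c_1-C\lambda^{p-1}\qquad\text{for }t<-\tfrac12 .
\]
So \eqref{eq:sub} holds with $f=0$ when $\lambda$ is small. This inequality is preserved under rescaling with length $1$ and height $\lambda/4$.

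If $3^\gamma\eta_0\le\lambda/4$, the rescaled function is at most $8(1+|x|)^\gamma$, and its time interval has length at most $2\lambda^{p-2}$. It therefore has $\Nc\le C\lambda^{p-2}$. We fix $\lambda$ so that this is at most $\varepsilon_0$, and then we fix $\eta_0$. Lemma \ref{lm:DG}(b) gives $z\le\lambda/4$ in $B_1$. Hence $v\ge\lambda/2$ in $B_1\times[-\frac12,\frac12]$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $\Sc$ be a measurable set of triples $(y,r,\tau)$, and let
\[
0<W<\iiint_\Sc\Gamma(0;y,r,\tau)\dd y\,\frac{\dd r}r\frac{\dd\tau}\tau .
\]
There is a neighbourhood $U$ of $(0,0)$, depending only on $\Sc,W,n,s,p,\Lambda$, with the following property. If $F\in\Bc_+$ and all triples in $\Sc$ are charged for $u_F$ at height $b$, then $u_F\ge\min\{b,cW\}$ in $U$.
\end{proposition}

\begin{proof}
By inner regularity we may assume that $\Sc$ is compact. Let $d(\tau)$ be the integral of $\Gamma\dd y\dd r/r$ over the section of $\Sc$ at $\tau$. Fix $\theta\le\frac16$ so small that $\sum_{i\ge1}(2\theta^{\gamma/(sp)})^i\le\eta_0$. Since
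\[
\int_0^\infty d(\tau)\frac{\dd\tau}\tau=\int_1^{1/\theta}\sum_{k\in\mathbb Z}d(a\theta^k)\frac{\dd a}a,
\]
there is $a$ such that $\tau_k=a\theta^k$ and $d_k=d(\tau_k)$ satisfy $\sum d_k\ge cW$. Only finitely many $d_k$ are nonzero.

Let $\mathcal K$ be the set of those $k$ for which $d_k>0$ and $2^kd_k\ge2^ld_l$ for all $l<k$. For any other $k$ with $d_k>0$, we have $d_k\le2^{l-k}d_l$, where $l$ is the last element of $\mathcal K$ before $k$. Hence $\sum_{\mathcal K}d_k\ge\frac12\sum d_k\ge cW$. For $k\in\mathcal K$, define $r_k$ by $h(r_k,\tau_k)=d_k$, and put
\[
b_k=c_2\sum_{l\in\mathcal K,\ l<k}d_l,\qquad U=\bigcap_{k\in\mathcal K}B_{r_k}\times(-\tfrac12\tau_k,\tfrac12\tau_k).
\]
We show by induction over $k\in\mathcal K$ that, as long as $b_k\le b$,
\begin{equation}\label{eq:ind}
u_F(x,t)\ge c_2\sum_{l\in\mathcal K,\ l\le k}d_l\one_{B_{r_l}}(x)\qquad\text{for }x\in\R^n,\ |t|\le\tfrac12\tau_k .
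\end{equation}

For $l<k$ in $\mathcal K$ we have both
\[
\frac{d_l}{d_k}\le2^{k-l}\qquad\text{and}\qquad\frac{d_l}{d_k}=\Bigl(\theta^{k-l}\Bigl(\frac{r_l}{r_k}\Bigr)^{sp}\Bigr)^{\frac1{p-2}} .
\]
Take their geometric mean, with weight $\gamma(p-2)/(sp)\in(0,1)$ on the second. This gives
\[
\frac{d_l}{d_k}\le\bigl(2\theta^{\gamma/(sp)}\bigr)^{k-l}\Bigl(\frac{r_l}{r_k}\Bigr)^\gamma .
\]
By the induction hypothesis, or by $u_F\ge0$ for the first index, it follows that for $|t|\le3\tau_k$,
\[
u_F-b_k\ge-\sum_{l\in\mathcal K,\ l<k}d_l\one_{\{|x|\ge r_l\}}\ge-\eta_0d_k\Bigl(\frac{|x|}{r_k}\Bigr)^\gamma .
\]
After rescaling with length $r_k$ and height $d_k$, Lemma \ref{lm:step} applies. It gives $u_F\ge b_k+c_2d_k$ in $B_{r_k}$ for $|t|\le\tau_k/2$, and \eqref{eq:ind} follows.

If the induction stops at an index with $b_k>b$, then $u_F\ge b_k>b$ in $U$. Otherwise, $u_F\ge c_2\sum_{\mathcal K}d_k\ge cW$ in $U$.
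\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pot}]
Let $f\in\Bc_+$. The upper bound is Proposition \ref{prop:upper}. If a cell $Q=Q_0(y,r,\tau)$ is saturated, then the function $f\one_Q$ shows that $(y,r,\tau)$ is charged for $u_f$ at every height. The lower bound therefore follows from Proposition \ref{prop:lower} and a translation.

Now let $f_j$ converge to $\mu$, with $\|f_j\|_{L^1}\le M$. For fixed $t$ and almost every $(y,r,\tau)$, the boundary of the cell $Q$ is $\mu$-null, and then $\iint_Qf_j\to\mu(Q)$. By Fatou's lemma and Lemma \ref{lm:P}(i),
\[
\liminf_j\PP[f_j]\ge\PP[\mu/2]\ge c\,\PP[\mu],
\]
which gives the lower bound.

For the upper bound, split $\PP[f_j]=\PP'_j+\PP''_j$ according to $\tau\ge\tau_0$ and $\tau<\tau_0$. By \eqref{eq:largetau} and the reverse Fatou lemma, $\limsup_j\PP_j'\le\PP[\mu]$ everywhere. By Lemma \ref{lm:P}(iv),
\[
\|\PP''_j\|_{L^1(\R^{n+1})}\le C\int_0^{\tau_0}\int_\R\int_{t-2\tau}^{t-\tau}\|f_j(t')\|_{L^1}\dd t'\dd t\,\frac{\dd\tau}\tau\le CM\tau_0 .
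\]
Hence $\|(u-C\PP[\mu])_+\|_{L^1}\le CM\tau_0$, by Fatou's lemma. It remains to let $\tau_0\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:data}]
In (a) we have $\PP[\mu](x,t)=\int_{t/2}^tP_\tau[u_0](x)\dd\tau/\tau$, and we apply Lemma \ref{lm:P}(i).

In (b) we have $|u_f|\le u_{|f|}$. A cell which is saturated for $|f|$ has $\tau\le t$. By H\"older's inequality, it also satisfies $hr^{n/q}\le C\tau^{1-1/\ell}\|f\|_{L^\ell(L^q)}$, where $h=h(r,\tau)$. Since $r^{sp}=\tau h^{p-2}$, this reads $h^{1+n(p-2)/(spq)}\le C\tau^\beta\|f\|_{L^\ell(L^q)}$. Now use \eqref{eq:Gamma} and integrate in $\tau$.
\end{proof}

\section{Boundary regularity}\label{sec:wiener}

We take $(x_0,t_0)=(0,0)$ and write $E=\R^{n+1}\setminus\Oc$. Let $N_\varrho$ denote the closed ball of radius $\varrho$ around the origin in $\R^{n+1}$. By Theorem \ref{thm:pot}, the conditions $u_f\le\omega$ and $\PP[f]\le\omega$ imply each other, up to replacing $\omega$ by $C\omega$.

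\begin{lemma}\label{lm:cap}
Let $f\in\Bc_+$ satisfy $u_f\le\omega$.
\begin{enumerate}
\item[(a)] Every saturated cell has $h(r,\tau)\le C\omega$. The same bound holds for every cell $Q$ with $\capa_\omega(Q)\ge h(r,\tau)r^n$.
\item[(b)] If $\supp f\subset N_\varrho$, then $\iint f\le C\omega\bigl(\varrho+(\varrho\,\omega^{p-2})^{1/(sp)}\bigr)^n$.
\item[(c)] Given $\varrho_1,\eta>0$, there is $\varrho>0$, independent of $f$, such that $\supp f\subset N_{2\varrho}$ implies $u_f\le\eta$ outside $N_{\varrho_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After a translation in time, in both cases the triple is charged at height $0$ for a nonnegative solution which is bounded by $C\omega$. Rescale and apply Lemma \ref{lm:plateau}.

(b) Let $\tau=2\varrho$, and choose $r$ so that $h(r,\tau)$ is twice the bound in (a). We can cover $N_\varrho$ by $C(1+\varrho/r)^n$ cells of this size, and none of them is saturated.

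(c) We estimate $\PP[f](x,t)$ for $(x,t)\notin N_{\varrho_1}$. Let $\tau_1$ and $\varrho$ be small in terms of $\varrho_1$ and $\omega$. A saturated cell with $\tau<\tau_1$ meets $N_{2\varrho}$, and by (a) it has $r^{sp}\le C\tau_1\omega^{p-2}$. Hence $|t|$ and $|y|$ are small, and $|x-y|\ge\varrho_1/4$. By \eqref{eq:Gamma}, these cells contribute at most $C\tau_1\omega^{p-1}\varrho_1^{-sp}$. For fixed $\tau_1$, the contribution of the remaining cells tends to zero with $\varrho$, by (b) and \eqref{eq:largetau}.
\end{proof}

\begin{lemma}\label{lm:bal}
Let $F\subset\R^{n+1}$ be compact and let $\omega>0$. There are $f_j\in\Bc_+$, supported within distance $1/j$ of $F$, such that $V_j=u_{f_j}$ satisfies $V_j\le\omega$ everywhere and $V_j\ge\omega-1/j$ in an open neighbourhood of $F$.
\end{lemma}

\begin{proof}
Let $U$ be the open $1/j$-neighbourhood of $F$. Solve
\[
V_t+\Lc V=k(\omega-V)_+\one_U,
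\]
with $V=0$ for large negative $t$. Testing with $(V-\omega)_+$ shows that $V\le\omega$. The right hand side belongs to $\Bc_+$, and by Lemma \ref{lm:cap}(b) its mass is bounded independently of $k$. Thus $z=\omega-V$ satisfies $0\le z\le\omega$ and $z_t+\Lc z\le0$, and $z\to0$ in $L^1(U)$ as $k\to\infty$.

Let $(x,t)$ be within distance $1/(2j)$ of $F$. Rescale around this point with height $1/j$ and a small length $R$, and consider the unit time interval preceding it. The part of $\Tc$ which comes from outside $U$ is at most $C(j,\omega)R^{sp}$. For fixed $R$, the rest of $\Nc$ tends to zero as $k\to\infty$, uniformly in $(x,t)$. We choose $R$ small and then $k$ large. Lemma \ref{lm:DG}(b) gives $z(x,t)\le1/j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wiener}]
\textbf{Sufficiency.} Assume that \eqref{eq:wiener} holds at all heights. Let $g$ be bounded and continuous, let $\eta\in(0,1)$, and put $\omega=2\|g\|_{L^\infty}+1$. Choose $\varrho_1$ so that $|g-g(0,0)|\le\eta$ in $N_{\varrho_1}$, and then choose $\varrho$ as in Lemma \ref{lm:cap}(c). Let $V_j$ be given by Lemma \ref{lm:bal} for $F=E\cap N_\varrho$.

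By Theorem \ref{thm:liao}, a subsequence of $V_j$ converges locally uniformly outside $F$. On $F$, it converges to $\omega$. Denote the limit by $V$. The quotients $J_p(DV_j)K^{1/p'}$ converge almost everywhere, and they are bounded in $L^{p'}$ locally outside $F$. The far part of the nonlocal term converges by dominated convergence. So $V$ is a continuous weak solution outside $F$, and in particular in $\Oc$. Moreover, $0\le V\le\omega$, and $V\le\eta$ outside $N_{\varrho_1}$.

We claim that $V\ge\omega-\eta$ near the origin. Choose $\omega'>0$ so that $\PP[f]\le\omega'$ implies $u_f\le\eta/2$. Let $\Sc$ be the set of triples for which
\[
\capa_{\omega'}\bigl(F\cap Q_0(y,r,\tau)\bigr)\ge h(r,\tau)r^n .
\]
This set is measurable, since the left hand side is upper semicontinuous in the triple.

The cells which are not contained in $N_\varrho$ make a finite contribution to \eqref{eq:wiener} at the height $\omega'$. Indeed, every contributing cell has $h(r,\tau)\le C\omega'$, by Lemma \ref{lm:cap}(a). For $\tau\ge\varrho/4$ we use the first estimate in \eqref{eq:Gamma}. For $\tau<\varrho/4$ such a cell has $r+|y|\ge\varrho/2$, and we use the second. Hence the integral of $\Gamma$ over $\Sc$ is infinite.

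For $j\ge2/\eta$, the open set $\{V_j>\omega-\eta/2\}$ contains $F$ (discarding one index if necessary). Intersect it with $B_{2r}(y)\times(-3\tau,-\frac34\tau)$ and apply the definition of the capacity. This shows that every triple in $\Sc$ is charged for $V_j$ at height $\omega-\eta$. Proposition \ref{prop:lower}, with $W$ large, gives $V_j\ge\omega-\eta$ in a neighbourhood of the origin which does not depend on $j$. This proves the claim.

The functions $v_\pm=\pm g(0,0)+2\eta+\omega-V$ satisfy $v_\pm\ge\pm g$ in all of $\R^{n+1}$. Thus $v_\pm\in\mathcal U_{\pm g}$, and \eqref{eq:comp} gives $-v_-\le\overline Hg\le v_+$. Near the origin, this yields $|\overline Hg-g(0,0)|\le3\eta$. So the origin is regular.

\textbf{Necessity.} Assume that the integral in \eqref{eq:wiener} is finite for some $\omega$. Let $W(\varrho)$ be the part of it where $\tau\le\varrho$. Choose $\omega_1>0$ so that $u_f\le\omega_1$ implies $\PP[f]\le\omega$. Fix $\varrho\in(0,1)$ so small that $CW(\varrho)<\omega_1/4$, with $C$ from Theorem \ref{thm:pot}.

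Let $f_j$ and $V_j$ be given by Lemma \ref{lm:bal} for $F=E\cap N_\varrho$ and the height $\omega_1$. Take a continuous function $g$, supported in $N_\varrho$, with $0\le g\le\omega_1=g(0,0)$. Then $V_j+1/j\in\mathcal U_g$, and so $\overline Hg\le V_j+1/j$.

Let $Q$ be a cell, and let $U$ be an open set containing $F\cap Q$. For large $j$, the function $f_j\one_Q$ is admissible in the definition of $\capa_\omega(U)$. Hence
\[
\limsup_j\iint_Qf_j\le\capa_\omega(F\cap Q)\le\capa_\omega(Q\setminus\Oc).
\]
Moreover, $F\cap Q_0(y,r,\tau)$ is empty for $\tau>\varrho$.

Fix a small $\tau_1>0$ and put $\tilde f_j=f_j\one_{\{t<-\tau_1\}}$. For large $j$, only cells with $\tau_1/2\le\tau\le2\varrho$ and $h(r,\tau)\le C\omega_1$ contribute to $\PP[\tilde f_j](0,0)$. By \eqref{eq:Gamma} and the reverse Fatou lemma, $\limsup_j\PP[\tilde f_j](0,0)\le W(\varrho)$. Theorem \ref{thm:pot} now gives
\begin{equation}\label{eq:small}
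u_{\tilde f_j}(0,0)<\omega_1/4\qquad\text{for large }j .
\end{equation}

Let $R=L(\tau_1\omega_1^{p-2})^{1/(sp)}$, where $L=L(n,s,p,\Lambda)$ is large. Suppose that $V_j(\cdot,-\tau_1)\ge\omega_1/2$ in $B_{2R}$. Consider $z=\omega_1/2-u_{\tilde f_j}$ on $(-\tau_1,0)$, rescaled with length $R$ and height $\omega_1/4$. This function is at most $2$, it is initially nonpositive in $B_2$, and it has $\Nc\le CL^{-sp}\le\varepsilon_0$. Lemma \ref{lm:DG}(b) gives $u_{\tilde f_j}(0,0)\ge\omega_1/4$, which contradicts \eqref{eq:small}.

Hence, for large $j$, there is a point $\xi\in B_{2R}\times\{-\tau_1\}$ with $V_j(\xi)<\omega_1/2$. If $\tau_1$ is small, then $\xi\in N_\varrho$. Since $V_j\ge\omega_1-1/j$ on $F$, we conclude that $\xi\in\Oc$, and $\overline Hg(\xi)\le\frac34\omega_1$. As $\tau_1\to0$, these points converge to the origin. So the origin is not regular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:petr}]
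Let $\tau<\frac12$ and $Q=Q_0(y,r,\tau)$. If $Q$ contributes to \eqref{eq:wiener}, then $r+|y|\ge R(\tau)$ and $h(r,\tau)\le C\omega$. By \eqref{eq:Gamma}, the two inner integrals in \eqref{eq:wiener} are then at most $C\tau\omega^{p-1}R(\tau)^{-sp}$. So \eqref{eq:wiener} fails if $\int_0^1R^{-sp}\dd\tau<\infty$.

Conversely, let $|y|\ge R(2\tau)+r$ and $c\omega/2\le h(r,\tau)\le c\omega$. Then $Q\subset E$. The function $f=h(r,\tau)(\tau|B_1|)^{-1}\one_Q$ has mass $h(r,\tau)r^n$. By \eqref{eq:contr} and Theorem \ref{thm:pot}, it satisfies $\PP[f]\le\omega$ if $c$ is small. Hence $Q$ contributes, and the inner integrals are at least $c(\omega)\min\{1,\tau R(2\tau)^{-sp}\}$.

Assume that $\int_0^1R^{-sp}\dd\tau=\infty$. If the minimum is less than $1$ for all small $\tau$, then its integral with respect to $\dd\tau/\tau$ diverges. Otherwise it equals $1$ along a sequence $\tau_i\to0$. By monotonicity it is then at least $\frac12$ on each interval $(\tau_i/2,\tau_i)$, and the integral again diverges.
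\end{proof}

\section*{Appendix A}

We justify the test functions by the usual regularization in time; compare \cite[Appendix B]{Tav}. Let $e$ be the solution under consideration, or the difference of two solutions. Let $e^\delta$ be its convolution in time with an even nonnegative mollifier. Let $\phi$ be nondecreasing and Lipschitz, and let $\zeta$ and $\chi$ be cutoff functions in space and in time. We test with $(\chi\zeta\phi(e^\delta))^\delta$.

The time derivative then gives the exact derivative $\chi\zeta\,\partial_t\int_0^{e^\delta}\phi$. The test functions are uniformly bounded, they are bounded in $L^p_tW^{s,p}_x$, and a subsequence converges almost everywhere. They therefore converge weakly in $L^p_tW^{s,p}_x$, and the nonlocal term passes to the limit. For the solutions $u_f$, continuity in $L^2$ allows $\chi$ to jump at the ends of the time interval. This covers all the test functions in Sections \ref{sec:local}--\ref{sec:wiener}.

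To prove \eqref{eq:comp}, let $\eta>0$ and $e=-\tilde v-v-\eta$. By the exterior and boundary conditions, $\{e\ge0\}$ is a compact subset of $\Oc$. The same is true of the support of $(e^\delta)_+$ when $\delta$ is small. We may therefore take $\phi(e)=e_+$, $\zeta=1$ and $\chi=\exp(-t)$ above. This gives
\[
\frac12\iint\chi\,e_+^2\dd x\dd t+\int\chi\,\bigl(\Ec(-\tilde v,e_+)-\Ec(v,e_+)\bigr)\dd t\le0 .
\]
The second term is nonnegative, since $J_p$ is increasing. Hence $e_+=0$, and \eqref{eq:comp} follows on letting $\eta\to0$.

\end{document}
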